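\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\Hc{\mathcal H}
\newcommand\Wc{\mathcal W}
\newcommand\Ec{\mathcal E}
\newcommand\Af{\mathfrak A}
\newcommand\hf{\mathfrak h}
\newcommand\Rb{\mathbb R}
\newcommand\one{\mathbf 1}
\newcommand\Op{\operatorname{Op}}
\newcommand\avg{\operatorname{avg}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\title{Twist operators and completeness of form factor expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Form factor expansions of correlation functions presuppose that multiparticle states span the space of states. In the Ising model this follows from the free-fermion structure. We prove it for every two-dimensional relativistic quantum field theory that has a mass gap, the split property for wedges, and only one vacuum. No integrability is assumed. The main tool is an analog of the Ising spin operator, which exchanges two copies of the theory on a half-line. We use it to construct a stress-energy tensor, show that it converges along almost every ray, and prove that the states which its limits cannot divide are one-particle states. The conditions used in the proof are verified for the weakly coupled $P(\varphi)_2$ models. These models are therefore asymptotically complete at all energies.
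\end{abstract}

\section{Introduction}

Much of what is believed about massive two-dimensional field theory was first learned from the Ising model. Its correlation functions can be computed because one knows a complete basis of multiparticle states, together with the matrix elements of the spin in that basis. Iorgov and Lisovyy \cite{IL} gave a short derivation of these matrix elements on a finite lattice. They ended by asking what could replace the fermions in a model that is not free.

The form factor approach to interacting field theories \cite{Smirnov} starts from the expansion
\begin{equation}\label{ff}
\la\Omega,A\,e^{i(tH-xP)}B\Omega\ra=\sum_{n\ge0}\ \sum_{a_1,\dots,a_n}\int_{\vartheta_1<\dots<\vartheta_n}\!\!d^n\vartheta\;
\la\Omega|A|\boldsymbol\vartheta,\boldsymbol a\ra\la\boldsymbol\vartheta,\boldsymbol a|B|\Omega\ra
\prod_{j=1}^n e^{im_{a_j}(t\cosh\vartheta_j-x\sinh\vartheta_j)} ,
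\end{equation}
where $|\boldsymbol\vartheta,\boldsymbol a\ra$ are outgoing states of particles with species $a_j$ and rapidities $\vartheta_j$. Away from free fermions, this starting point is itself a problem. Formula (\ref{ff}) says that the theory is \emph{asymptotically complete}. Finding local conditions that imply this property is a question going back to Haag and Swieca \cite{HS}.

There have been several approaches. For the weakly coupled $P(\varphi)_2$ models \cite{GJS}, Bethe--Salpeter equations give completeness in the two-particle \cite{SZ} and three-particle \cite{CD} energy ranges. All energies can be treated if the interaction is cut off in space \cite{DG}, so that particles do not interact at infinity. In the axiomatic setting, Dybalski and G\'erard \cite{DyG} obtained a criterion for completeness in terms of particle detectors. Finally, Lechner \cite{Lechner} proved completeness for models built on a Fock space from a prescribed factorizing $S$-matrix. To our knowledge, completeness has not been proved for any relativistic theory with particle production.

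The situation is better in $N$-body quantum mechanics \cite{SS}, where geometric proofs were found by Graf \cite{Graf} and Yafaev \cite{Yafaev}. They use the configuration space of a fixed number of constituents, which field theory does not provide.

The Ising model suggests a substitute. The derivation in \cite{IL} rests on the fact that conjugation by the spin operator applies a global symmetry to the fermions on a half-line. An arbitrary theory acquires a global symmetry when it is doubled, namely the exchange of the two copies. The corresponding half-line operator is known both as a disorder operator \cite{DL,Muger,Schl} and as a branch-point twist field \cite{CCD}. Applied to $\psi\otimes\Omega$, it cuts the state $\psi$ into a left and a right part.

Using this operator, we prove two results.
\begin{itemize}
\item A two-dimensional relativistic theory with a mass gap, the split property for wedges and only one vacuum is asymptotically complete (Theorem~\ref{main}). The existence of particles is part of the conclusion.
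\item Every $P(\varphi)_2$ model with sufficiently small coupling is asymptotically complete (Theorem~\ref{pphi}). The bound on the coupling does not depend on the energy.
\end{itemize}

The key step is the convergence of the twist operator along a ray $x=vt$. The second primitive of the energy density is, on large scales, a convex function of $x$. Because of the mass gap, it has a corner of definite size wherever there is matter. If we subtract a parabola and maximize, the maximum avoids the corners and therefore sits in the vacuum. There the primitive is linear in time, so the maximum is convex in time. This supplies a monotone observable of the kind used in \cite{Graf,Yafaev}.

The paper is arranged as follows. Section~\ref{s2} states the assumptions and introduces the twist. Section~\ref{s3} shows that a state of bounded energy differs from the vacuum only in a bounded total volume. The stress-energy tensor is constructed in Section~\ref{s4}, and the convergence of the twist is proved in Section~\ref{s5}. Scattering states are introduced in Section~\ref{s6} and shown to be complete in Section~\ref{s7}. Section~\ref{s8} treats $P(\varphi)_2$. We end with some open questions.

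\section{Twist operator and cutting maps}\label{s2}

Let $U(z)=e^{i(tH-xP)}$, $z=(t,x)$, act on a separable Hilbert space $\Hc$, with spectrum in the forward cone and an invariant unit vector $\Omega$. We write $X(z)=U(z)XU(z)^*$ and abbreviate $(0,x)$ to $x$. Further,
\[
M=\sqrt{H^2-P^2},\qquad Q=1-|\Omega\ra\la\Omega|,\qquad \one_E=\one(H\le E),\qquad \Hc_E=\one_E\Hc,\qquad \|X\|_E=\|X\one_E\|.
\]
Brackets $\la\,\cdot\,\ra$ denote vacuum expectations.

Let $\Wc$ be the von Neumann algebra of the right wedge. Thus $\Omega$ is cyclic and separating for $\Wc$, and $\Wc(z)\subset\Wc$ for $x\ge|t|$. By Borchers' theorem \cite{Borchers}, the modular group $e^{-2\pi isK}$ acts on translations as the group of boosts, and the modular conjugation $J$ acts as the reflection:
\[
K(z)=K+tP-xH,\qquad J\Wc(z)J=\Wc'(-z).
\]
An operator is \emph{local} in $(a,b)$ if it commutes with $\Wc'(a)$ and $\Wc(b)$. We use the same term for several copies of the theory, and for \emph{operator-valued} operators $\Hc\otimes\mathfrak k\to\Hc\otimes\mathfrak k'$ with auxiliary spaces $\mathfrak k,\mathfrak k'$.

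Our assumptions are the following.
\begin{itemize}
\item[(A1)] \emph{Mass gap.} $M\ge m>0$ on $\Omega^\perp$.
\item[(A2)] \emph{Split property for wedges.} For some choice of the unit of length, there is a type I factor between $\Wc(1)$ and $\Wc(-1)$.
\item[(A3)] \emph{Only one vacuum.} For every local $A$ and every $E$,
\[
\lim_{R\to\infty}\Bigl\|\one_E\Bigl(\frac1R\int_0^RA(x)\,dx-\la A\ra\Bigr)\one_E\Bigr\|=0 .
\]
\end{itemize}
The last condition says that a state of bounded energy cannot look like another vacuum on a long interval. It excludes, for example, the kink--antikink states of the ordered Ising phase.

Constants $C,c>0$ may depend on the energy bound. The operators to which we apply $\|\cdot\|_E$ change the energy by a bounded amount, so these estimates can be multiplied at the price of increasing $E$.

The type I factor gives a decomposition $\Hc=\Hc_-\otimes\Hc_+$. Let $F$ be the flip on $\Hc\otimes\Hc$, and let $\sigma$ exchange only the two factors $\Hc_+$. Then
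\begin{equation}\label{sigma}
\sigma=\sigma^*=\sigma^{-1},\qquad \sigma F=F\sigma,\qquad \sigma\in\Wc(-1)^{\otimes2},\qquad F\sigma\in\Wc'(1)^{\otimes2},\qquad\la\sigma\ra\ne0 .
\end{equation}
Indeed, $\la\sigma\ra$ is the trace of the squared reduced density matrix of $\Omega$. We use (A2) only through (\ref{sigma}).

Fix a Schwartz function $f\ge0$ on $\Rb^2$ with integral one and Fourier transform supported in $|p|<m/100$. Put
\[
S=\la\sigma\ra^{-1}\int f(z)\sigma(z)\,dz .
\]
This operator is self-adjoint, commutes with $F$, and changes the energy by less than $m/100$. By (A1), it fixes $\Omega\otimes\Omega$.

We call $X$ \emph{twisted local} in $(a,b)$ if $X\in\Wc(a)^{\otimes2}$ and $FX\in\Wc'(b)^{\otimes2}$. A product of two such operators is local. An operator is \emph{concentrated} in $(a,b)$ if it is within $O(d^{-\infty})$ in norm of a local, or twisted local, operator in $(a-d,b+d)$. The sign $\approx$ denotes equality up to $O(d^{-\infty})$, where $d$ is the spacelike distance between the regions involved. Errors that decrease faster than any power of the relevant length are called \emph{negligible}.

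Thus $S(z)A\approx AS(z)$ for a local $A$ to the left of $z$, and $S(z)A\approx FAF\,S(z)$ for $A$ to the right of $z$. Inserting a twist between two distant local operators gives the cluster property $\la XY\ra\approx\la X\ra\la Y\ra$. The same argument applies to partial vacuum expectations of operator-valued $X,Y$.

Define the \emph{cut} $V(z):\Hc\to\Hc\otimes\Hc$ by $V(z)\psi=S(z)(\psi\otimes\Omega)$. Then $V(z)\Omega=\Omega\otimes\Omega$ and $V(z)^*(\Omega\otimes\Omega)=\Omega$. Moreover,
\begin{equation}\label{cut}
\begin{gathered}
V(z)A\approx(A\otimes1)V(z)\ \ (A\text{ left of }z),\qquad V(z)A\approx(1\otimes A)V(z)\ \ (A\text{ right of }z),\\
(1\otimes V(z'))V(z)\approx(V(z)\otimes1)V(z')\quad(z'\text{ right of }z).
\end{gathered}
\end{equation}
The last relation is $S_{23}(z')S_{12}(z)\approx S_{12}(z)S_{13}(z')$.

The positive operator $\mathsf C=V(0)^*V(0)$ is concentrated near the origin, is untwisted, and fixes $\Omega$. We use (A3) only through its consequence
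\begin{equation}\label{uniq}
\frac1R\int_0^R\mathsf C(x)\,dx\ge c\quad\text{as forms on }\Hc_E,\text{ for }R\ge R(E).
\end{equation}

Two twists move the content of an interval into the second copy. For $a<b$, put
\[
V_{ab}\psi=S(b)S(a)(\psi\otimes\Omega),\qquad
\Pi_{ab}=(1\otimes\la\Omega|)V_{ab},\qquad B_{ab}=(1\otimes Q)V_{ab},\qquad \Lambda_{ab}=(\la\Omega|\otimes1)V_{ab}.
\]
The first three are concentrated in $(a,b)$, with the second copy regarded as auxiliary. Also $\Lambda_{ab}\psi=X_\psi\Omega$, where $X_\psi$ is concentrated in $(a,b)$ and $\|X_\psi\|\le C\|\psi\|$. The same is true of $\Lambda_{ab}^*$. For a local, possibly operator-valued $A$ well inside $(a,b)$, we have
\begin{equation}\label{extract}
V_{ab}A\approx(1\otimes A)V_{ab},\qquad \Lambda_{ab}A\Omega\approx A\Omega,\qquad A\Pi_{ab}\approx0\ \text{ if }A\Omega=0 .
\end{equation}
Clustering in the second copy gives $V_{ab}^*V_{ab}\approx\mathsf C(a)\mathsf C(b)$. For the interval $(-2^k,2^k)$ we write $\Pi_k,\Lambda_k$.

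On $\Omega^\perp$, the rapidity $\vartheta$ and $K$ form a canonical pair commuting with $M$. Hence $\Omega^\perp=L^2(\Rb;\hf)$, where $M$ acts on $\hf$ and $K=\pm i\partial_\vartheta$.

\begin{lemma}\label{boost}
Let $\theta\in C_c^\infty(\Rb)$ and $r,L\ge1$.
\begin{itemize}
\item[(i)] If $X$ is local in $(-r,r)$, possibly operator-valued, then
\[
\|(K^j\theta(H/L)\otimes1)X(\Omega\otimes\kappa)\|\le C_j(rL)^j\|X\|\,\|\kappa\|.
\]
\item[(ii)] The operator $\theta(H)\Lambda_{ab}$ is compact.
\item[(iii)] The vectors $A\Omega$ with local $A$ are dense in $\Hc$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose first that there is no auxiliary space. Since $X(r)\in\Wc$ and $X(-r)\in\Wc'$, we have $\|e^{\mp\pi K}e^{\mp irP}X\Omega\|\le\|X\|$. The two functions $e^{\mp irM\sinh\vartheta}(X\Omega)(\vartheta)$ therefore extend analytically to opposite sides of the real axis, with $L^2$ bounds on horizontal lines. The exponentials and their inverses are bounded for $M\cosh(\operatorname{Re}\vartheta)\le CL$ and $|\operatorname{Im}\vartheta|\le1/(rL)$. Cauchy's estimate gives the claim. In particular, $\|K^j\theta(H/L)\Lambda_l\|\le C(2^lL)^j$.

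In general, let $\xi=X(\Omega\otimes\kappa)$ and $2r\le2^k<4r$, and write
\[
\xi=\sum_{l\ge k}\Lambda_l\xi_l,\qquad \xi_l=(1-\Lambda_{l-1})\cdots(1-\Lambda_k)\xi .
\]
The vector $\xi_l$ is created from $\Omega$ by an operator-valued operator of norm at most $C^l\|X\|\|\kappa\|$, concentrated in $(-2^{l-1},2^{l-1})$. By (\ref{extract}), $\xi_{l+1}$ is negligible on the scale $2^l$. Summing over $l$ proves (i).

(ii) We follow \cite{BDAL}. After a translation, it suffices to show that $\theta(H)X_n\Omega\to0$ for a bounded, weakly null sequence $X_n$ local in $(1,r)$. With $Y_n=JX_n^*J\in\Wc'(-1)$,
\[
\|e^{-\pi K/2}X_n\Omega\|^2=\la X_n^*Y_n\ra=\la\sigma(Y_n\otimes X_n^*)\sigma\ra\to0 .
\]
Hence $\chi(K/R)X_n\Omega\to0$ for every cutoff $\chi\in C_c^\infty$ equal to one near zero. By (i) and the boundedness of $[K,\theta(H)]$, we have $\theta(H)X_n\Omega=\theta(H)\chi(K/R)X_n\Omega+O(1/R)$. Now let $n\to\infty$ and then $R\to\infty$.

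(iii) As $r\to\infty$, we have $V(-r)\psi\to\Omega\otimes\psi$ for $\psi\in\Wc\Omega$, and $V(r)\psi\to\psi\otimes\Omega$ for $\psi\in\Wc'\Omega$. Both sets are dense. Hence $\Lambda_k\to1$ strongly.
\end{proof}

\section{Integrability of local perturbations of the vacuum}\label{s3}

Put $N_k=(1-\Pi_k)^*(1-\Pi_k)$ and $D_k=\avg B_{ab}^*B_{ab}$. Here the average is over $a\in2^k[-3,-2]$ and $b\in2^k[2,3]$.

\begin{lemma}\label{integr}
As forms on $\Hc_E$, we have $\int N_k(x)\,dx\le C2^k$ and $\int D_k(x)\,dx\le C2^k$. For large $k$,
\begin{equation}\label{ND}
\int N_k(x)\,dx\le C\int D_k(x)\,dx+O(2^{-\infty k}).
\end{equation}
\end{lemma}

\begin{proof}
The bound on $D_k$ is an argument of Buchholz \cite{Buch}. The operator $B=B_{ab}$ lowers the energy of the first copy by at least $m/2$. Translate it in that copy. Let $X=\int_{-L}^LB(x)^*B(x)\,dx$ and $\beta(E)=\|\one_EX\one_E\|$. In $\|X\psi\|^2$, commute the two middle factors $B(x)B(y)^*$. The norm of their commutator has integral $O(2^k)$ in $y$. For unit $\psi\in\Hc_E$ this gives
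\[
\la\psi,X\psi\ra^2\le\|X\psi\|^2\le\iint\|B(y)B(x)\psi\|^2\,dx\,dy+C2^k\la\psi,X\psi\ra
\le\bigl(\beta(E-\tfrac m2)+C2^k\bigr)\la\psi,X\psi\ra .
\]
Iterating in $E$, we get $\beta(E)\le C2^k$ uniformly in $L$.

Next, let $Y$ be concentrated in $(-2^{k-1},2^{k-1})$, with $Y\Omega=0$ and norm polynomial in $2^k$. Then
\begin{equation}\label{expand}
Y=\sum_{l\ge k}Y\Pi_k\cdots\Pi_{l-1}(1-\Pi_l),\qquad
\|Y\Pi_k\cdots\Pi_l\|=O(2^{-\infty l}).
\end{equation}
Indeed, $Y\Pi_k\cdots\Pi_{l-1}$ annihilates $\Omega$, has norm at most $C^l$, and is concentrated in $(-2^{l-1},2^{l-1})$. So the last relation in (\ref{extract}) applies.

We have $V_{ab}^*V_{ab}\approx V(b)^*(\mathsf C(a)\otimes1)V(b)$. Using (\ref{uniq}) twice, we obtain $\|\phi\|^2\le C\avg\|V_{ab}\phi\|^2$ for $\phi$ of bounded energy and large $k$. Take $\phi=(1-\Pi_k)\psi$. By (\ref{extract}),
\[
V_{ab}(1-\Pi_k)=\bigl(1\otimes(1-\Pi_k)\bigr)B_{ab}+Y_{ab},
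\]
where $Y_{ab}$ has negligible norm and annihilates $\Omega$. Expanding it by (\ref{expand}), we find on $\Hc_E$
\[
N_k\le CD_k+\sum_{l>k}\varepsilon_lN_l,\qquad\varepsilon_l=O(2^{-\infty l}).
\]
Let $\nu=\sup_{l\ge k_0}2^{-l}\|\one_E\int_{-L}^LN_l(x)\,dx\,\one_E\|$, which is finite. For large $k_0$ the last inequality gives $\nu\le C+\nu/2$, uniformly in $L$. This proves both claims about $N_k$ for $k\ge k_0$. For smaller $k$, apply (\ref{expand}) to $Y=1-\Pi_k$.
\end{proof}

The expansion (\ref{expand}) and the bound on $\int N_k$ also hold on $\Hc\otimes\Hc$, with $\Pi_k\otimes\Pi_k$ in place of $\Pi_k$. There $Y$ may be twisted, since $Y^*Y$ is then untwisted.

A \emph{density} is a series $Z=\sum_nZ_n$ whose terms are all twisted or all untwisted and have the following properties.
\begin{itemize}
\item $Z_n$ and $Z_n^*$ annihilate the vacuum and change the energy by at most a fixed amount.
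\item $\|Z_n\|\le C^n$, and $Z_n$ is concentrated in $(-C^n,C^n)$, uniformly in $n$.
\item $\|Z_n\|_E=O(2^{-\infty n})$ for every $E$.
\end{itemize}
Examples with a single term are $1-\mathsf C$, $S^2-1$ and the derivatives of $S$. We write $Z(g)=\int g(x)Z(x)\,dx$.

\begin{lemma}\label{dens}
For every density $Z$ and every $E$, there is a positive untwisted density $N=\sum c_lN_l$, with $c_l=O(2^{-\infty l})$, such that
\begin{equation}\label{dom}
|\la\phi,Z\psi\ra|^2\le\la\phi,N\phi\ra\la\psi,N\psi\ra\qquad(\phi,\psi\in\Hc_E).
\end{equation}
Consequently $\|Z(g)\|_E\le C\|g\|_\infty$, and $\int\|Z(x)\psi\|^2dx\le C\|\psi\|^2$ for $\psi\in\Hc_E$.
\end{lemma}

\begin{proof}
Apply (\ref{expand}) on both sides of $Z_n$, starting from the first $k$ with $2^k\ge2C^n$. This writes $Z_n$ as $\sum_{j,l\ge k}(1-\Pi_j)^*Z_{jl}(1-\Pi_l)$. Here $Z_{kk}=Z_n$, and every other coefficient has norm $O(2^{-\infty\max(j,l)})$. The Cauchy--Schwarz inequality gives (\ref{dom}). The other claims follow from Lemma~\ref{integr}.
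\end{proof}

We will use three consequences.

First, $1-\mathsf C$ is a density for any operator with the properties of $S$. So (\ref{uniq}) remains true if $S$ is averaged over boosts with a smooth, compactly supported weight. We make this replacement, after which $[K\otimes1+1\otimes K,S]$ is a density. For the same reason, the doubled theory with twist $S\otimes S$ satisfies (\ref{uniq}), and everything below applies to it.

Second, $S^2-1$ is a density. Hence a cut whose position is averaged over a window of length $R$ is isometric on $\Hc_E$ up to $O(1/R)$.

Third, let $Z$ be a density on $\Hc$, and put $Z(g,h)=Z(g)\otimes1+1\otimes Z(h)$ for bounded $g,h$. Let $g^a,h^a$ be obtained by exchanging $g$ and $h$ on $(a,\infty)$. Then, for $\Psi$ of bounded energy,
\begin{equation}\label{transport}
\int\bigl\|\bigl(Z(g,h)S(a)-S(a)Z(g^a,h^a)\bigr)\Psi\bigr\|^2da\le C\|\Psi\|^2 .
\end{equation}
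Indeed, the contribution of the point $a+u$ is the translate by $a$ of a twisted density whose bounds decrease rapidly in $u$. The functions $g,h$ may depend on $a$.

\section{The stress-energy tensor}\label{s4}

The split property yields local implementations of symmetries \cite{BDL}. We need densities with quantitative bounds.

\begin{lemma}\label{noether}
There are symmetric densities $T^{00}$, $T^{01}$, $T^{11}$ on $\Hc$ such that
\[
\partial_tT^{00}+\partial_xT^{01}=0,\qquad\partial_tT^{01}+\partial_xT^{11}=0,\qquad T^{00}(1)=H,\qquad T^{01}(1)=P,
\]
where $1$ is the constant function.
\end{lemma}

\begin{proof}
Put $\Ec^-_z(Y)=V(z)^*(Y\otimes1)V(z)$ and $\Ec^+_z(Y)=V(z)^*(1\otimes Y)V(z)$. By (\ref{cut}), the following hold up to negligible errors.
\begin{itemize}
\item[(a)] $\Ec_z^+(Y)$ is localized to the right of $z$, and a factor of $Y$ localized far to the right of $z$ can be taken out of $\Ec_z^+$. The mirror statements hold for $\Ec_z^-$.
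\item[(b)] $\Ec^+_z\Ec^-_w=\Ec^-_w\Ec^+_z$ if $w$ is far to the right of $z$.
\end{itemize}
If $G$ is a linear combination of $H,P,K$, then also
\begin{equation}\label{add}
\Ec^-_z(G)+\Ec^+_z(G)=\mathsf C(z)G+V(z)^*[G\otimes1+1\otimes G,S(z)](\,\cdot\otimes\Omega),
\end{equation}
and the last term is concentrated near $z$.

We first normalize these maps. Let $f_k(y)=4^{-k}f(y/2^k)$ and $Y_k=1-\int f_k(y)\mathsf C(y)\,dy$. By Lemma~\ref{dens}, $\|Y_k\|_E\le C2^{-k}$, and $Y_k$ changes the energy by $O(2^{-k})$. Therefore $\|Y_1\cdots Y_n\|_E=O(2^{-\infty n})$. Set
\[
\Ec_z^{\pm,n}(X)=\sum_{k=1}^n(Y_1\cdots Y_{k-1})(z)\int f_k(y)\,\Ec^\pm_{z+y}(X)\,dy .
\]
Then $\Ec_z^{\pm,n}(1)=1-(Y_1\cdots Y_n)(z)$. Properties (a) and (b) persist at distances of order $4^n$. In the rest of the proof, $\simeq$ means equality up to $O(2^{-\infty n})$ in every $\|\cdot\|_E$, together with derivatives in $z$.

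Put $G^n(z,w)=\Ec_z^{+,n}\Ec_w^{-,n}(G)$. Here we replace $G$ by $\theta(H/2^n)G\theta(H/2^n)$, with $\theta=1$ near zero. For large $n$ this has no effect on $\Hc_E$.

The unboundedness of $K$ causes no difficulty. It acts only on a copy lying between two cuts. In that copy, the vector is created from $\Omega$ by an operator-valued operator concentrated in a bounded interval, for example by $S_{23}(w)S_{12}(z)S_{23}(w)$. The same holds for the errors made in using (\ref{cut}), or in replacing $S$ by twisted local approximants. By Lemma~\ref{boost}(i), $K$ costs only a factor polynomial in $2^n$ and in the length of the interval.

Let $z,w,w'$ be ordered from left to right, at distances of order $4^n$. The normalized form of (\ref{add}) is
\[
\Ec_w^{-,n}(G)+\Ec_w^{+,n}(G)=\bigl(1-(Y_1\cdots Y_n)(w)\bigr)G+A_w,
\]
where $A_w$ is localized around $w$ on the scale $2^n$. Apply $\Ec_z^{+,n}\Ec_{w'}^{-,n}$ and use (a) and (b). The result is
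\begin{equation}\label{far}
G^n(z,w')\simeq G^n(z,w)+G^n(w,w')-A_w .
\end{equation}
The last two terms do not depend on $z$. So the $z$-derivatives of $G^n(z,w)$ are independent of $w$, up to $\simeq$. The same holds if the cut at $w'$ has index $n+1$.

Let $u_n(z)$ be $G^n(z,4^n)$ with $G=K(z)$, and define at $z=0$
\[
T_n^{00}=\partial_x^2u_n,\qquad T_n^{01}=-\partial_t\partial_xu_n,\qquad T_n^{11}=\partial_t^2u_n .
\]
Since $K(z)$ is affine in $z$, at least one derivative falls on the cut at $z$. Thus (\ref{far}) allows us to move the second cut. Also, $\Ec^{+,n+1}-\Ec^{+,n}$ contains the factor $Y_1\cdots Y_n$. It follows that $T_{n+1}^{\mu\nu}\simeq T_n^{\mu\nu}$.

Each $T_n^{\mu\nu}$ has norm at most $C^n$ and is concentrated in $(-8^n,8^n)$. Both it and its adjoint annihilate $\Omega$. Hence $T^{\mu\nu}=\lim T_n^{\mu\nu}$ is a density. By (\ref{far}), $T^{\mu\nu}(z)$ agrees up to $\simeq$ with the corresponding second derivative of $u_n(z)$ for $|z|\le4^n/2$. The conservation laws follow.

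Let $A$ be a local operator smeared over the Poincar\'e group, with bounded energy transfer. Up to negligible errors, (\ref{cut}) gives $u_n(z)A\Omega=0$ for $z$ near $4^n/2$, and $u_n(z)A\Omega=K(z)A\Omega$ for $z$ near $-4^n/2$. Integrating between these points, we get $T^{00}(1)A\Omega=HA\Omega$ and $T^{01}(1)A\Omega=PA\Omega$. These identities extend to $\Hc_E$ by Lemmas~\ref{boost}(iii) and~\ref{dens}. Finally, replace each $T^{\mu\nu}$ by its symmetric part.
\end{proof}

From now on we write $Z[g]=\int g(x/t)Z(t,x)\,dx$. The cutoff $\theta=\theta(H)$ is smooth, satisfies $0\le\theta\le1$, equals one up to well above $E$, and vanishes above some $E'$.

\begin{lemma}\label{quant}
Let $g\ge0$ be smooth and constant near $\pm\infty$, and put $X=\theta T^{00}[g]\theta$. As $t\to\infty$:
\begin{itemize}
\item[(i)] $X\ge-o(1)$.
\item[(ii)] Suppose that $g=1$ on an open interval $I$, that $h$ is bounded with compact support in $I$, and that $\chi\in C_c^\infty((-\infty,m/2))$. Then $\|Z[h]\chi(X)\|_E=O(t^{-1/4})$ for every density $Z$.
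\end{itemize}
The same holds in the doubled theory, where $Z$ may be twisted.
\end{lemma}

\begin{proof}
Let $\mathbf V\psi=(V_{ab}\psi)_{a,b}$, with all operators taken at time $t$. Here $a$ and $b$ are averaged independently over windows of length proportional to $t$. The map $\mathbf V$ is isometric up to $O(1/t)$.

(i) By (\ref{transport}), $\avg\int_a^bT^{00}\,dx=\mathbf V^*(1\otimes H)\mathbf V+O(t^{-1/2})$. A single cut gives the analogous formula for half-lines. Positive combinations of these averaged indicator functions and of constants approximate $g$ uniformly. Lemma~\ref{dens} then gives (i).

(ii) Place the windows in $tI$, on the two sides of $t\operatorname{supp}h$. By (\ref{transport}),
\[
\mathbf VX=(X\otimes1+1\otimes H)\mathbf V+O(t^{-1/2})\quad\text{on }\Hc_{E+1}.
\]
The conservation law gives $[H,X]=O(1/t)$. So $e^{iuX}$ maps $\Hc_E$ into $\Hc_{E+1}$ up to $O(|u|/t)$, and Fourier transformation yields
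\[
\mathbf V\chi(X)=\chi(X\otimes1+1\otimes H)\mathbf V+O(t^{-1/2})\quad\text{on }\Hc_E .
\]
By (i) and (A1), the first term on the right is annihilated by $1\otimes Q$. Thus $\phi=\chi(X)\psi$ satisfies $(1\otimes Q)\mathbf V\phi=O(t^{-1/2})$. Now (\ref{dom}) and (\ref{transport}) give
\[
\|Z[h]\phi\|^2\le C\la\phi,N[|h|]\phi\ra=C\la\mathbf V\phi,(1\otimes N[|h|])\mathbf V\phi\ra+O(t^{-1/2})=O(t^{-1/2}).\qedhere
\]
\end{proof}

\section{The asymptotic twist}\label{s5}

In this section we work in the doubled theory. Thus $H$, $P$ and $T^{\mu\nu}$ denote sums over the two copies.

\subsection{Macroscopic variables}

Consider finitely many self-adjoint operators $X_i(t)$. Each has the form $\theta(T^{00}[g]+T^{01}[h])\theta$, with $g,h$ smooth and constant near $\pm\infty$, or equals
\[
s=\theta\int k(y)S(t,yt)\,dy\;\theta,\qquad k\in C_c^\infty,\quad\int k=1 .
\]
They are uniformly bounded. By the conservation laws, $t\dot X_i$ is a finite sum of terms $\theta Z[h]\theta$, where $h\in C_c^\infty$ and $Z$ is a density commuting with the flip.

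For such $Z$, the commutators $[T^{0\nu}(u),Z]$ and $[S(u),Z]$ are densities whose bounds decrease rapidly in $u$. With $(P^0,P^1)=(H,P)$, Lemma~\ref{dens} gives
\begin{equation}\label{comm}
\bigl[T^{0\nu}[g],Z[h]\bigr]=[P^\nu,Z][gh]+O(1/t),\qquad\Bigl[\int k(y)S(t,yt)\,dy,\,Z[h]\Bigr]=O(1/t).
\end{equation}
These formulas also hold if $h$ is merely constant near $\pm\infty$. If $Z=T^{0\mu}$, the term $[P^\nu,Z][gh]$ is $O(1/t)$, by conservation and integration by parts. In general it is the time derivative of a bounded operator, up to $O(1/t)$.

Let $t_n=n^2$ and $\Delta X_i=X_i(t_{n+1})-X_i(t_n)$. Over this time interval each $X_i$ changes by $O(1/n)$. Integrating (\ref{comm}) against $dt/t$, we obtain
\begin{equation}\label{slow}
\Delta X_i=O(n^{-1}),\qquad [H,X_i],\ [H,\Delta X_i],\ [X_i,X_j],\ [X_i,\Delta X_j]=O(n^{-2}).
\end{equation}

For a smooth function $\alpha$ of the variables, cut off outside a large cube, put
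\[
\Op_n\alpha=\int\hat\alpha(\xi)\,e^{i\xi\cdot X(t_n)}\,d\xi .
\]
By (\ref{slow}) and Duhamel's formula,
\begin{equation}\label{calc}
\begin{aligned}
\Op_n\alpha\,\Op_n\beta&=\Op_n(\alpha\beta)+O(n^{-2}),\\
\Op_{n+1}\alpha-\Op_n\alpha&=\sum_i\Op_n(\partial_i\alpha)\,\Delta X_i+O(n^{-2}).
\end{aligned}
\end{equation}
If $\alpha\ge0$ on the cube, then $\Op_n\alpha\ge-Cn^{-c}$. To see this, apply the product formula to $\sqrt{\alpha+n^{-c}}$ with small $c$.

Call the variables of the form $\theta T^{00}[g_i]\theta$ \emph{energy variables}. Let $\mathcal C$ be the set of points of the cube whose energy coordinates equal $\int g_i\,d\mu$ for one positive measure $\mu$ on $[-\infty,\infty]$ of mass at most $E'$. This set is compact and convex. By Lemma~\ref{quant}(i), every linear inequality among the energy coordinates that holds on $\mathcal C$ holds for the operators, up to $o(1)$. A partition of unity then shows that $\Op_n\alpha=O(n^{-2})$ if $\alpha$ vanishes near $\mathcal C$.

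\subsection{Monotone observables}

Fix $v\in\Rb$ and $\eta>0$. Then choose $\rho>0$ small, and finally $d>0$ much smaller, with $\eta/d$ an integer. Let $v_j=v+jd$ run over $[v-2\eta,v+2\eta]$. Let $\Phi$ be smooth and convex, with $\Phi(y)=\max(y,0)$ for $|y|\ge d/2$, and put $\Phi_j(y)=\Phi(y-v_j)$. Omitting the factors $\theta$, introduce the variables
\[
r_j=T^{00}[\Phi_j-\Phi_0],\qquad q_j=T^{00}[\Phi_j-y\Phi_j']+T^{01}[\Phi_j'].
\]
The conservation laws give
\begin{equation}\label{motion}
t\dot r_j=w_j:=q_j-q_0-r_j,\qquad t\dot q_j=T^{11}[\Phi_j'']-2T^{01}[y\Phi_j'']+T^{00}[y^2\Phi_j''].
\end{equation}

We also use $s$, with $k$ supported in $|y-v|<\eta/4$, and energy variables $h_j$ and $h_*$ whose test functions take values in $[0,1]$. The test function of $h_j$ equals one for $|y-v_j|\le d$ and vanishes for $|y-v_j|\ge2d$. That of $h_*$ equals one for $|y-v|\le\eta/3$ and vanishes for $|y-v|\ge\eta/2$.

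Call $\alpha(r,q,s)$ \emph{admissible} if, near $\mathcal C$, the derivative $\partial\alpha/\partial q_j$ vanishes unless $h_j<m/4$, and $\partial\alpha/\partial s$ vanishes unless $h_*<m/4$. By Lemma~\ref{quant}(ii), the terms with $\Delta q_j$ and $\Delta s$ in (\ref{calc}) are then $O(n^{-3/2})$ between vectors of $\Hc_E$. Thus
\begin{equation}\label{step}
\one_E\Bigl(\Op_{n+1}\alpha-\Op_n\alpha-\frac2n\Op_n(D\alpha)\Bigr)\one_E=O(n^{-3/2}),\qquad D=\sum_{j\ne0}w_j\frac{\partial}{\partial r_j}.
\end{equation}
If $D\alpha\ge0$, the sequence $\one_E\Op_n\alpha\,\one_E$ is bounded and increasing up to summable errors. It therefore converges strongly. Since $[H,\Op_n\alpha]\to0$, the vectors $(\Op_n\alpha)\Psi$ converge for $\Psi\in\Hc_{E-1}$.

Let $\mathsf m(u)$ be the function $\max_ju_j$ convolved with a smooth probability density supported in $\max_j|u_j|<d^2/2$. It is convex, $\sum_j\partial_j\mathsf m=1$, and $\partial_j\mathsf m=0$ unless $u_j\ge\max u-d^2$. For $a\in\{v-\eta,v,v+\eta\}$ put
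\[
\phi_a=\mathsf m\Bigl(\bigl(r_j-(v_j-a)^2/2\rho\bigr)_j\Bigr),\qquad\Gamma_a=q_0+\phi_a+D\phi_a .
\]

\begin{lemma}\label{graf}
The function $\Gamma_a$ is admissible, and $D\Gamma_a\ge0$.
\end{lemma}

\begin{proof}
Since $Dw_j=-w_j$, we have
\[
D\Gamma_a=\sum_{j,l}(\partial_j\partial_l\mathsf m)\,w_jw_l\ge0,\qquad \partial\Gamma_a/\partial q_j=\partial_j\mathsf m .
\]
On $\mathcal C$, the number $r_j$ is a convex function of $v_j$ with slope in $[-E',0]$. Suppose that $j$ maximizes $r_j-(v_j-a)^2/2\rho$ to within $d^2$. Then $|v_j-a|\le2E'\rho+d$, so $j\pm4$ belong to the grid. Comparing with these two indices gives
\[
r_{j+4}+r_{j-4}-2r_j\le16d^2/\rho+2d^2 .
\]
The function $\Phi_{j+4}+\Phi_{j-4}-2\Phi_j$ is nonnegative, and is at least $d$ for $|y-v_j|\le2d$. Hence $h_j\le16d/\rho+2d<m/8$. By compactness, the weaker bound $h_j<m/4$ holds near $\mathcal C$.
\end{proof}

\begin{theorem}\label{twist}
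For almost every $v$, the strong limit $\Sigma_v=\lim_{t\to\infty}S(t,vt)$ exists. It is a self-adjoint unitary operator commuting with translations.
\end{theorem}

\begin{proof}
Put
\[
e=\frac{\phi_{v-\eta}+\phi_{v+\eta}-2\phi_v}{\eta},\qquad u=De,\qquad b=D(e+u).
\]
Then $e+u=(\Gamma_{v-\eta}+\Gamma_{v+\eta}-2\Gamma_v)/\eta$. So $u$ is admissible, $Du=b-u$, and $|b|\le C\sum_aD\Gamma_a$. For large $C$, the admissible function $\Xi=C\sum_a\Gamma_a-u^2/2$ satisfies $D\Xi\ge u^2+|b|$ on the cube.

On $\mathcal C$, the function $\phi_a$ differs by $O(\rho+d)$ from the value of $r_j$ at $v_j=a$. Therefore
\begin{equation}\label{tent}
\Bigl|e-\int\tau_\eta\,d\mu\Bigr|\le C\frac{\rho+d}{\eta}<\frac m{64},\qquad\tau_\eta(y)=\max\bigl(1-|y-v|/\eta,\,0\bigr).
\end{equation}
Let $\chi$ be smooth, equal to one on $(-\infty,m/32]$ and zero on $[m/16,\infty)$. By (\ref{tent}), the function $\alpha=(\chi(e)+\chi'(e)u)s$ is admissible. Moreover,
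\[
|D\alpha|=|(\chi''(e)u^2+\chi'(e)b)s|\le C\,D\Xi .
\]

Let $\Psi\in\Hc_{E-1}$. Applying (\ref{step}) to $\Gamma_a$, $\Xi$ and $\alpha+C\Xi$, we see that $\Op_n(e+u)\Psi$, $\Op_n(u^2)\Psi$ and $(\Op_n\alpha)\Psi$ converge. We also get $\sum_n n^{-1}\la\Psi,\Op_n(u^2)\Psi\ra<\infty$. Hence $(\Op_nu)\Psi\to0$, and both $(\Op_ne)\Psi$ and $s\,\Op_n(\chi(e))\Psi$ converge.

Since $\rho$ and $d$ can be arbitrarily small, (\ref{tent}) shows that $\la\Psi,T^{00}[\tau_\eta]\Psi\ra$ converges along $t_n$. Tent functions span a dense subspace of $C_0(\Rb)$. So the limit equals $\int\tau_\eta\,d\mu_\Psi$ for a finite positive measure $\mu_\Psi$ that does not depend on $v$ or $\eta$. By (\ref{tent}) again,
\[
\limsup_n\|(1-\Op_n\chi(e))\Psi\|^2\le C\mu_\Psi([v-\eta,v+\eta]),
\]
with $C$ independent of $\eta$.

The difference $\int k(y)S(t,yt)\,dy-S(t,vt)$ equals $(\partial_xS)[h]$, with $h$ bounded and supported in $|y-v|\le\eta/4$. By Lemma~\ref{quant}(ii), it tends to zero on $\Op_n(\chi(e))\Psi$. This is uniform for $t_n\le t\le t_{n+1}$, since the variables change by $O(1/n)$ there. So the oscillation of $S(t,vt)\Psi$ at infinity is at most $C\mu_\Psi([v-\eta,v+\eta])^{1/2}$. Letting $\eta\to0$, we get convergence whenever $v$ is not an atom of $\mu_\Psi$.

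A countable dense set of vectors $\Psi$ now gives strong convergence outside a countable set of $v$. By Lemma~\ref{dens}, $\int\|Z(t,vt)\Psi\|^2dv=O(1/t)$ for every density $Z$. Taking $Z=S^2-1$, $[H,S]$ and $[P,S]$ proves the remaining claims.
\end{proof}

\section{Scattering states}\label{s6}

We return to one copy. Call $v$ \emph{regular} if the conclusion of Theorem~\ref{twist} holds. Then $V_v\psi=\Sigma_v(\psi\otimes\Omega)$ is an isometry intertwining the translations. Both $V(t,vt)\to V_v$ and $V(t,vt)^*\to V_v^*$ hold strongly.

Let $\Hc^{(1)}$ be the closed span of the eigenvectors of $M$ in $\Omega^\perp$. Embedded eigenvalues are allowed. Let $\phi\in\Hc^{(1)}$ have velocities $P/H$ in a compact interval $I$. A \emph{creator} of $\phi$ is a polynomially bounded family $A_t$ with two properties. First, $A_t\Omega\to\phi$. Second, for every open interval $I'\supset I$, the operator $A_t$ is within $O(t^{-\infty})$ of an operator local in $tI'$ at time $t$.

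Creators exist for a total set of vectors. If $\phi=g(P)\one(M=\mu)A\Omega$, with $A$ local and $g\in C_c^\infty$, smear $A$ with the function whose Fourier transform is
\[
g(p_1)\,h\bigl(\sqrt t\,(p_0-\omega)\bigr)\,e^{it(p_0-\omega)},\qquad\omega=\sqrt{\mu^2+p_1^2},\quad h\in C_c^\infty,\quad h(0)=1 .
\]
The localization follows by non-stationary phase, and $A_t\Omega\to\phi$ by dominated convergence. This is the Haag--Ruelle construction with an additional time average; compare \cite{Herbst}. For an isolated mass, the usual Haag--Ruelle operators are also creators.

Suppose that $\phi_1,\dots,\phi_n$ have creators with disjoint intervals $I_1<\dots<I_n$. By (\ref{cut}),
\[
XY\Omega\approx V(t,vt)^*(X\Omega\otimes Y\Omega)
\]
if $X$ is to the left and $Y$ to the right of the cut. Induction on $n$ shows that the outgoing state
\[
\phi_1\times\dots\times\phi_n=\lim_{t\to\infty}A^1_t\cdots A^n_t\Omega
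\]
exists. It equals $V_v^*(\phi_1\otimes(\phi_2\times\dots\times\phi_n))$ for any regular $v$ between $I_1$ and $I_2$. So it does not depend on the creators, and it extends continuously and multilinearly.

If a regular $v$ separates $I_j$ from $I_{j+1}$, then (\ref{cut}) gives
\[
V_v(\phi_1\times\dots\times\phi_n)=(\phi_1\times\dots\times\phi_j)\otimes(\phi_{j+1}\times\dots\times\phi_n),
\]
where an empty product is $\Omega$. Decompose two outgoing states along a common fine partition of the velocities and apply these isometries. Their scalar product is then seen to be that of the symmetric Fock space over $\Hc^{(1)}$. We denote the closed span of the outgoing states, including $\Omega$, by $\Hc^{\rm out}$. It is translation invariant.

\begin{lemma}\label{glue}
For regular $v$, we have $V_v^*(\Hc^{\rm out}\otimes\Hc^{\rm out})\subset\Hc^{\rm out}$.
\end{lemma}

\begin{proof}
It suffices to consider outgoing states whose velocity intervals avoid $v$. Write their approximants as $X_-X_+\Omega$ and $Y_-Y_+\Omega$, with the signs indicating the side of the cut. Then
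\[
V(t,vt)^*(X_-X_+\Omega\otimes Y_-Y_+\Omega)\approx\la Y_-X_+\ra\,X_-Y_+\Omega .
\]
The right side converges to a multiple of an outgoing state.
\end{proof}

\section{Indivisible states and completeness}\label{s7}

Call a vector $\psi\perp\Omega$ of bounded energy \emph{indivisible} if $(Q\otimes Q)V_v\psi=0$ for almost every $v$. One-particle vectors are indivisible. We analyze indivisible vectors through the total pressure
\[
\Theta_\tau=\frac1\tau\int_0^\tau dt\int T^{11}(t,x)\,dx .
\]
On $\Hc_E$ it is bounded uniformly in $\tau$, commutes with $P$, and satisfies $[H,\Theta_\tau]=O(1/\tau)$.

In this section we regard vectors of $\Omega^\perp$ as $\hf$-valued functions of the momentum. A \emph{localized vector} is a vector $A\Omega\perp\Omega$ of bounded energy, with $A$ concentrated in a bounded interval. By Lemma~\ref{boost}(i), localized vectors are continuous functions.

\begin{lemma}\label{virial}
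(i) If $\psi$ is indivisible, then $\Theta_\tau\psi\to P^2H^{-1}\psi$ as $\tau\to\infty$.

(ii) Let $\hf_0\subset\hf$ be a finite-dimensional subspace of an eigenspace of $M$. The convergence is uniform on the unit ball of $L^2(\Rb;\hf_0)\cap\Hc_E$.
\end{lemma}

\begin{proof}
Let $g$ be smooth and constant near $\pm\infty$, with $g(y)=y$ for $|y|\le5$.

(i) By the conservation laws,
\[
\frac d{dt}\bigl(tT^{0\nu}[g]\bigr)=T^{1\nu}[g']+T^{0\nu}[g-yg'],\qquad T^{10}=T^{01}.
\]
The region $|x|>5t$ contributes $o(1)$ on localized vectors, and hence on every vector of bounded energy. Therefore
\begin{equation}\label{vir}
T^{00}[g]\psi\to P\psi,\qquad T^{01}[g]\psi-\Theta_t\psi\to0 .
\end{equation}
On the other hand, (\ref{transport}) and Theorem~\ref{twist} give
\[
T^{0\nu}[g]\psi\to g(-\infty)P^\nu\psi+\int g'(v)\,V_v^*(1\otimes P^\nu)V_v\psi\,dv .
\]
For indivisible $\psi$, we have $V_v^*(1\otimes P^\nu)V_v\psi=P^\nu V_v^*(1\otimes Q)V_v\psi$. So the limit is $P^\nu\psi'$, with the same vector $\psi'\perp\Omega$ for both values of $\nu$. By (\ref{vir}), $H\psi'=P\psi$ and $\Theta_t\psi\to P\psi'$.

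(ii) For a bounded continuous function $\xi$ of bounded energy, define
\[
J_\xi u=\int u(y)U(y)\xi\,dy,\qquad u\in L^2(\Rb).
\]
Then $\|J_\xi\|=\sqrt{2\pi}\sup_p\|\xi(p)\|$. We must show that $\|(\Theta_\tau-P^2H^{-1})J_\zeta\|\to0$ for $\zeta(p)=\zeta_0(p)\kappa$, where $\zeta_0\in C_c^\infty$ and $\kappa\in\hf_0$.

By Lemma~\ref{boost}(iii) and boost covariance, the values of localized vectors at any given momentum are dense in $\hf$. A partition of unity in $p$ shows that $\zeta$ is a uniform limit of localized vectors $\xi$ with a common energy bound.

For localized $\xi$, the vector $(\Theta_\tau-P^2H^{-1})\xi$ is orthogonal to $\Omega$ and is created in $(-2\tau,2\tau)$, up to negligible tails. By clustering, functions $u$ with supports $10\tau$ apart have almost orthogonal images. Up to an absolute factor and an error $o(1)$, the norm may therefore be tested on $u$ supported in $[-\tau,\tau]$.

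For such $u$, put $g_\tau(x)=g(x/\tau)$. Conservation and locality give
\[
\Theta_\tau J_\xi u=\bigl(e^{i\tau H}T^{01}(g_\tau)e^{-i\tau H}-T^{01}(g_\tau)\bigr)J_\xi u+o(1)\|u\|.
\]
Also, $T^{01}(g_\tau)U(y)\xi-g_\tau(y)PU(y)\xi$ is a vector of size $O(1/\tau)$, orthogonal to $\Omega$ and created near $y$. By clustering, $\|T^{01}(g_\tau)J_\xi-PJ_\xi g_\tau\|\to0$.

All the operators involved are uniformly bounded, so these statements pass from $\xi$ to $\zeta$. Since $HJ_\zeta=J_\zeta\,\omega(p)$, we obtain
\[
\Theta_\tau J_\zeta u=PJ_\zeta\bigl(g(y/\tau+\omega'(p))-g(y/\tau)\bigr)u+o(1)\|u\|=PJ_\zeta\,\omega'(p)u+o(1)\|u\| .
\]
The last step uses $|\omega'|\le1$ and $[y/\tau,\omega']=O(1/\tau)$. As $\omega'=p/\omega$, this proves (ii).
\end{proof}

We now prove a Mourre estimate by an induction of the type used in \cite{FH}. For a point $p=(p_0,p_1)\ne0$ of the energy-momentum spectrum, let $\varrho(p)$ be the supremum of the numbers $a$ such that $\one_\Delta\Theta_\tau\one_\Delta\ge a\one_\Delta$ for some $\tau$ and some neighborhood $\Delta$ of $p$. This function is lower semicontinuous.

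By time averaging, such an inequality persists up to $o(1)$ for all large $\tau$. Since $[H,\Theta_\tau]\to0$, a partition of unity gives the following statement. If $b$ is continuous and $b<\varrho$ on a compact set, then $\Theta_\tau\ge b(H,P)$ on the corresponding spectral subspace for all large $\tau$.

Put
\[
\varrho_2(p)=\min\{\varrho(q)+\varrho(q'):q+q'=p\},
\]
where $q,q'$ are nonzero points of the spectrum and $\min\emptyset=\infty$.

\begin{lemma}\label{mourre}
Let $p$ have mass $\mu$, and let $a<\varrho_2(p)$. There are a time $\tau$, a neighborhood $\Delta$ of $p$, and a finite-dimensional space $\hf_0\subset\ker(M-\mu)$ such that
\[
\one_\Delta\Theta_\tau\one_\Delta\ge\one_\Delta(a-C\pi_0),
\]
where $\pi_0$ is the projection onto $L^2(\Rb;\hf_0)$.
\end{lemma}

\begin{proof}
Fix $a<a'<\varrho_2(p)$. By semicontinuity and the statement above, we can choose $\tau$ and a neighborhood $\Delta'$ of $p$ such that
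\begin{equation}\label{two}
\Theta_\tau\otimes1+1\otimes\Theta_\tau\ge a'
\end{equation}
on the vectors in the range of $Q\otimes Q$ with total energy-momentum in $\Delta'$. From now on $\tau$ is fixed.

For large $k$, define
\[
\mathbf W\psi=2^{-k/2}\bigl(B_{y+a_1,\,y+a_2}\psi\bigr)_{y,a_1,a_2},\qquad \mathcal N=\mathbf W^*\mathbf W=2^{-k}\int D_k(y)\,dy .
\]
Here $y$ carries Lebesgue measure, and $a_1,a_2$ are averaged as in the definition of $D_k$. By Lemma~\ref{integr}, $\mathcal N\le C$ at bounded energy.

For the opposite bound, let $Z=\int_0^RT^{00}(x)\,dx$ with $R=2^{k-2}$. Then $H=R^{-1}\int Z(y)\,dy$ and $\|Z\|_E\le C$. The proof of Lemma~\ref{dens} gives $Z\le CN_k+\sum_{l>k}O(2^{-\infty l})N_l$. By (\ref{ND}), $H\le C\mathcal N+o(1)$. So $c\le\mathcal N\le C$ on $\Hc_E\cap\Omega^\perp$, uniformly in large $k$.

The commutators of $S$ with the doubled $H$, $P$ and $\Theta_\tau$ are densities. Each commutes with the other twist in $B$, up to a density with negligible bounds. By Lemma~\ref{dens}, $\mathbf W$ intertwines $H,P,\Theta_\tau$ with their doubled versions up to $O(2^{-k/2})$. In particular, $\mathcal N$ asymptotically commutes with all three.

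Let $\varepsilon>0$, and choose a real polynomial $h$ with $|xh(x)^2-1|<\varepsilon$ on $[c,C]$. Let $\psi$ be a unit vector with spectrum in a fixed compact neighborhood of $p$ inside $\Delta'$. For large $k$, the vector $\mathbf Wh(\mathcal N)\psi$ has the same norm and expected pressure as $\psi$, and has spectrum in $\Delta'$, all up to $O(\varepsilon)$. Its second factor is orthogonal to $\Omega$. Split the first factor into $\Omega$ and $\Omega^\perp$, which the pressure preserves. Then (\ref{two}) gives
\begin{equation}\label{compact}
\la\psi,\Theta_\tau\psi\ra\ge a'-C\varepsilon-C2^{-k}\avg\int\|\mathsf K\,U(y)^*h(\mathcal N)\psi\|^2dy,
\qquad\mathsf K=Q\Lambda_{a_1a_2}\theta(H).
\end{equation}

Now fix $k$. The operator $\mathsf K$ is compact by Lemma~\ref{boost}(ii), and it is norm continuous in $a_1,a_2$. The range of $\mathsf K^*$ consists of localized vectors, and clustering gives $\|\mathsf KU(y)\mathsf K^*\|=O(|y|^{-\infty})$. For $\mathsf K'=(1-\pi)\mathsf K$, with $\pi$ a projection of finite rank,
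\[
\Bigl\|\int U(y)\mathsf K'^*\mathsf K'U(y)^*dy\Bigr\|\le\int\|\mathsf K'U(y)\mathsf K'^*\|\,dy .
\]
This tends to zero as $\pi\uparrow1$, by dominated convergence. The same estimate lets us replace the average by a finite sum.

The operator $\mathcal N$ commutes with $P$ and preserves localized vectors. So, up to $\varepsilon$, the last term of (\ref{compact}) is minus a finite sum of terms
\[
\int|\la\xi_i(p_1'),\psi(p_1')\ra_\hf|^2\,dp_1'
\]
with localized $\xi_i$. As $\Delta$ shrinks to $p$, continuity of $\xi_i$ shows that $\one_\Delta(\xi_i-\kappa_i)\to0$ uniformly, where $\kappa_i=\one(M=\mu)\xi_i(p_1)$. Take $\hf_0$ to be the span of the $\kappa_i$, and $\varepsilon$ small.
\end{proof}

\begin{theorem}\label{main}
Assume (A1)--(A3), or more generally (A1), (\ref{sigma}) and (\ref{uniq}). Then
\[
\Hc^{\rm out}=\Hc^{\rm in}=\Hc .
\]
In particular, the $S$-matrix is unitary and (\ref{ff}) holds for all bounded $A,B$. The set of particle masses has countable closure.
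\end{theorem}

\begin{proof}
Let $\mathcal S$ be the closure of the set of nonempty finite sums of particle masses. Let $\mathcal T=\mathcal S+\mathcal S$, which is a closed subset of $\mathcal S$. We prove three statements by induction on $E$, in steps of $m/2$:
\begin{itemize}
\item[(a)] If $p_0\le E$, then $\varrho(p)\ge p_1^2/p_0$, with strict inequality unless the mass of $p$ lies in $\mathcal S$.
\item[(b)] The set $\mathcal S\cap[0,E]$ is countable.
\item[(c)] $\Hc_E\subset\Hc^{\rm out}$.
\end{itemize}
They are trivial for $E<m$. Assume them for $E$, and let $p$ have mass $\mu$ and $p_0\le E+m/2$. If $p=q+q'$, then
\[
\frac{q_1^2}{q_0}+\frac{q_1'^2}{q_0'}\ge\frac{p_1^2}{p_0}.
\]
Equality holds only if $q$ and $q'$ are parallel, in which case their masses add. By (a), $\varrho_2(p)\ge p_1^2/p_0$, with strict inequality if $\mu\notin\mathcal T$.

If $\mu$ is not an eigenvalue, Lemma~\ref{mourre} gives $\varrho(p)\ge\varrho_2(p)$. If it is, average the inequality of that lemma over time. This gives $\Theta_{\tau'}\ge a-o(1)$ on the range of $\one_\Delta(1-\pi_0)$. By Lemma~\ref{virial}(ii), $(\Theta_{\tau'}-P^2H^{-1})\one_\Delta\pi_0\to0$ in norm. Hence $\varrho(p)\ge p_1^2/p_0$. This proves (a) for $E+m/2$.

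Suppose that $\mu\notin\mathcal T$. Choose $a$ and $\Delta$ in Lemma~\ref{mourre} so that $a>\sup_\Delta p_1^2/p_0$. Time averaging and Lemma~\ref{virial}(i) give
\begin{equation}\label{none}
\psi\text{ indivisible},\quad\psi=\one_\Delta\psi,\quad\pi_0\psi=0\quad\Longrightarrow\quad\psi=0 .
\end{equation}
Applied to one-particle vectors, this shows that particle masses cannot accumulate at $\mu$. So every point of $\mathcal S\cap[0,E+m/2]$ is an eigenvalue or lies in $\mathcal T$. The latter part is countable by the induction hypothesis. This proves (b).

Finally, let $\psi\in\Hc_{E+m/2}$ be orthogonal to $\Hc^{\rm out}$. The vector $(Q\otimes Q)V_v\psi$ lies in $\Hc_E\otimes\Hc_E$. By (c) and Lemma~\ref{glue}, it is orthogonal to $V_v\psi$, so it vanishes. Thus $\psi$ is indivisible and orthogonal to $\Hc^{(1)}$, and the same holds for its spectral projections. By (\ref{none}), the mass of $\psi$ is supported in the countable set $\mathcal T\cap[0,E+m/2]$. Then $\psi\in\Hc^{(1)}$, and so $\psi=0$.

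The proof for $t\to-\infty$ is identical. Formula (\ref{ff}) is Parseval's identity for the outgoing states.
\end{proof}

\section{Weakly coupled $P(\varphi)_2$ models}\label{s8}

Consider the field of mass $m_0>0$ with interaction $\lambda{:}\mathcal P(\varphi){:}$, where $\mathcal P$ is a polynomial bounded below. Let $\Af(I)$ be the time-zero von Neumann algebra of the free field in the interval $I$, and let $\omega_0$ be the Fock vacuum. Put $\omega(k)=\sqrt{m_0^2+k^2}$ and $j=\lambda{:}\mathcal P'(\varphi){:}$. We use the following known facts.

\begin{itemize}
\item[(F1)] For small $\lambda\ge0$, the model has a unique invariant vacuum vector and a mass gap $m\ge m_0/2$ \cite{GJS}. It acts in an irreducible, locally normal representation of the algebras $\Af(I)$. The dynamics has propagation speed one and is locally given by the spatially cut off Fock Hamiltonian. The field equation $(\Box+m_0^2)\varphi=-j$ and the $\varphi$-bounds hold \cite{GJ3,GJ}.

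\item[(F2)] For every $\varepsilon>0$ and all sufficiently small $\lambda$,
\begin{equation}\label{jbound}
\pm j(g)\le\varepsilon\bigl(H+|\operatorname{supp}g|\bigr)\qquad(|g|\le1),
\end{equation}
where $|\operatorname{supp}g|$ is Lebesgue measure. This is the bound of a local perturbation by the integral of the change in vacuum energy density \cite{FS}. For the polynomials $\lambda(\mathcal P+s\mathcal P')$ with $|s|\le1/\varepsilon$, that density tends to zero with $\lambda$.

\item[(F3)] Let $\hat e_k(p)=\hat e(p-k)$, $k\in\mathbb Z$, where $\hat e\in C_c^\infty$ and $\sum_k|\hat e_k|^2=1$. Put $\mathsf n=\sum_k\omega(k)^{1/2}a^*(e_k)a(e_k)$. The locally normal states $\rho$ with $\sup_x\rho(\mathsf n(x))\le1$ form a norm precompact set on each $\Af(I)$ \cite[Section~4]{GJ3}. (The local number operators used there are dominated by rapidly decreasing averages of $\mathsf n(x)$. The case of locally normal states reduces to that of Fock states by putting the modes outside a large interval in their vacuum.)

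\item[(F4)] The free field satisfies (A2) \cite{Muger,BL}, and the operators local in $I$ are exactly those of $\Af(I)$ \cite{Araki}.
\end{itemize}

We take $\Wc$ to be generated by the $\Af(I)$ with $I\subset(0,\infty)$. The vacuum is cyclic and separating for it by the Reeh--Schlieder theorem.

\begin{lemma}\label{close}
For every bounded interval $I$ and every $\delta>0$, there is $\lambda_0>0$ with the following property. If $\lambda<\lambda_0$, $E$ is arbitrary and $R\ge R(E,\lambda)$, then for every unit vector $\psi\in\Hc_E$ the state
\[
\rho_{\psi,R}(A)=\frac1R\int_0^R\la\psi,A(x)\psi\ra\,dx
\]
is within $\delta$ of $\omega_0$ in norm on $\Af(I)$.
\end{lemma}

\begin{proof}
By (F3), it suffices to prove
\begin{equation}\label{number}
\limsup_{R\to\infty}\ \sup_\psi\rho_{\psi,R}(\mathsf n)\le C\varepsilon^2,
\end{equation}
with $\varepsilon$ as in (\ref{jbound}) and $C$ independent of $E$ and $\lambda$. Indeed, states with $\sup_x\rho(\mathsf n(x))\to0$ converge to $\omega_0$ on Weyl operators, and precompactness upgrades this to local norm convergence.

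Let $\bar\rho$ be a limit point of $\rho_{\psi,R}$ as $R\to\infty$, with $\psi$ allowed to vary. We take the limit also on smeared fields, which local operators approximate in $\|\cdot\|_E$. The first argument in the proof of Lemma~\ref{integr} shows that $\bar\rho(A^*A)=0$ for every smeared local $A$ that lowers the energy. So $\bar\rho$ is a translation-invariant ground state. Denote its GNS vector by $\bar\Omega$ and its Hamiltonian by $\bar H\ge0$.

We claim that (\ref{jbound}) holds with $\bar H$ in place of $H$. Let $A$ be local and smooth in time, with $\|A\|\le1$, and let $g$ have compact support. At $n$ equally spaced, well separated sites of $[0,R]$, apply to $\psi$ the measurement with Kraus operators $sA$ and $(1-s^2A^*A)^{1/2}$. For each outcome, use (\ref{jbound}) with a translate of $g$ at each site where $sA$ occurred. Sum over outcomes. By locality the sites contribute additively, while the initial energy $E$ appears only once. The second Kraus operator changes the expected energy by $O(s^4)$ per site. Average over the offset of the sites, divide by $ns^2$, and let $R\to\infty$ and then $s\to0$. We obtain
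\[
\pm\bar\rho(A^*j(g)A)\le\varepsilon\bar\rho(A^*[H,A])+\varepsilon|\operatorname{supp}g|\,\bar\rho(A^*A).
\]
The vectors $A\bar\Omega$ form a core, so the claim follows. For $|g|\le1$ supported in a unit interval, we therefore have
\begin{equation}\label{jb2}
\|(\bar H+1)^{-1/2}j(g)\bar\Omega\|\le C\varepsilon,\qquad\|(H+1)^{-1/2}j(g)\psi\|\le C_E .
\end{equation}

In terms of the energy transfer $p_0$, the operator $a(e_k)$ is the field with Fourier multiplier $(\omega-p_0)/\sqrt{2\omega}$, cut off to momenta near $k$. Split it smoothly into a part $a_k^-$ with $p_0\le-\omega/4$ and a part $a_k^+$ with $p_0\ge-\omega/2$.

The part $a_k^-$ annihilates $\Hc_E$ for all but finitely many $k$, and it annihilates $\bar\Omega$ for every $k$. By the field equation, $a_k^+$ is $j$ smeared with the multiplier $-1/(\sqrt{2\omega}\,(\omega+p_0))$ and the same cutoffs. Decompose it dyadically in $p_0$, and into unit intervals in space. Then (\ref{jb2}) gives
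\[
\|a_k^+\bar\Omega\|^2\le C\varepsilon^2\omega(k)^{-2},\qquad\|a_k^+(x)\psi\|^2\le C_E\,\omega(k)^{-2}.
\]
Since $\sum_k\omega(k)^{-3/2}<\infty$, dominated convergence yields (\ref{number}).
\end{proof}

\begin{theorem}\label{pphi}
For every $m_0>0$ and every polynomial $\mathcal P$ bounded below, there is $\lambda_0>0$ such that the $\lambda\mathcal P(\varphi)_2$ model is asymptotically complete for $0\le\lambda<\lambda_0$.
\end{theorem}

\begin{proof}
We check (\ref{sigma}) and (\ref{uniq}).

Let $\sigma_0$ be the free twist. For $b\ge a+2$, the operator $\tau_{ab}=\sigma_0(a)\sigma_0(b)$ is a self-adjoint unitary in $\Af(a-1,b+1)^{\otimes2}$, by (F4). It therefore also acts in the interacting theory. There it commutes with $F$ and flips $\Af(a+1,b-1)^{\otimes2}$.

For $L\gg l$, put $X=\tau_{l,L}$ and $Y=F\tau_{0,L+l}$. Then $XY=F\tau_{0,l}\tau_{L,L+l}$, and $Y$ commutes with $e^{itH}Xe^{-itH}$ for $|t|<l-2$. Fredenhagen's cluster theorem \cite{Fred} gives
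\[
\bigl|\la\tau_{0,l}\tau_{L,L+l}\ra-\la X\ra\la Y\ra\bigr|\le e^{-m(l-2)} .
\]
As $L\to\infty$, the first term tends to $\la\tau_{0,l}\ra^2$. In the free theory, this tends to $\la\sigma_0\ra^4>0$ as $l\to\infty$. Fix a large $l$, and apply Lemma~\ref{close} with $\psi=\Omega$. For small $\lambda$, we find that $|\la X\ra|$ stays bounded away from zero as $L\to\infty$. This step is related to the derivation of an area law from clustering in \cite{BH}.

Let $\tilde\sigma$ be a weak limit point of $\tau_{0,L}$. It is self-adjoint and has nonzero vacuum expectation. It satisfies $\tilde\sigma A=\beta(A)\tilde\sigma$ for $A\in\Af(I)^{\otimes2}$, where $\beta$ is the involutive automorphism defined by $\sigma_0$. By irreducibility, $\tilde\sigma^2$ is a positive scalar. After normalization, we obtain an operator $\sigma$ satisfying (\ref{sigma}).

The product $\sigma(z)\sigma(z')$ is the image of the corresponding product formed on Fock space from $\sigma_0$ and the spatially cut off dynamics. Indeed, the latter product is local by (F4), and the two implement the same automorphism. For $z'=0$, the relative phase has square one, because $\sigma(z)^2=1$. It equals one by continuity, and the general case follows by multiplication.

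As $\lambda\to0$, this Fock space product converges strongly to its free counterpart. Let $\omega_\lambda$ be the interacting vacuum. By Lemma~\ref{close}, applied on an interval large enough to control the tails of $f$, the quantity
\[
\la\sigma\ra^2\rho_{\psi,R}(\mathsf C)=\iint f(z)f(z')\,(\rho_{\psi,R}\otimes\omega_\lambda)\bigl(\sigma(z)\sigma(z')\bigr)\,dz\,dz'
\]
is at least half of its free vacuum value $\la\sigma_0\ra^2$. This holds for all small $\lambda$, all $E$, and $R\ge R(E,\lambda)$. It proves (\ref{uniq}), and Theorem~\ref{main} applies.
\end{proof}

\section{Discussion}

We have shown that multiparticle states are complete in two-dimensional theories with a mass gap, the split property for wedges and a single vacuum. The half-line exchange of two copies replaces both the Ising fermions and the configuration space of $N$-body theory.

The most interesting model left open is the Ising field theory in a magnetic field. At the critical temperature its mass gap is known \cite{CJN1}, and the particle content expected of its two-point function is discussed in \cite{CJN2}. We expect (A2) and (A3) to hold there, but have not verified them.

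With several vacua, one should allow the second copy to be in any of them. The limits of the resulting twists ought to produce multikink states. Lattice models, including the chiral Potts chain raised in \cite{IL}, present a different obstacle. Our monotone observables use the equality of energy current and momentum density, which is a consequence of Lorentz invariance. We do not know what should replace it on the lattice.

\end{document}
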